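\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}
\newcommand{\pdm}{\subseteq}\newcommand{\sm}{\setminus}\newcommand{\pmn}{\emptyset}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\E}{\mathsf{E}\,}\newcommand{\vare}{\varepsilon}
\newcommand{\HN}{\boldsymbol{H}_{\!N}}
\newcommand{\HNK}{\boldsymbol{H}^{K}_{\!N}}
\newcommand{\HNent}{\boldsymbol{H}^{\mathsf{ent}}_{\!N}}
\newcommand{\clH}{\mathsf{cl}(\HNent)}
\newcommand{\ex}{\mathsf{ex}}

\begin{document}
\title{Entropy region and inequalities of bounded length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The closure of the entropy region cannot be approximated by short
inequalities. For every $K$ and $\delta>0$, matroids on $n$ elements are
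constructed that have rank at least $n^{1-\delta}$ and satisfy all information
inequalities with at most $K$ terms. Yet, if a random vector has the same
functional dependences as such a matroid, its joint entropy is at most a
constant times the largest entropy of a coordinate. Hence Shannon inequalities,
strengthened by any finite list of non-Shannon ones, can overestimate a joint
entropy by the factor $n^{1-o(1)}$. The exponent is optimal, as the factor $n$
is never exceeded. The bound on entropy uses only selfadhesivity. Consequences
are drawn for join queries and index coding.
\end{abstract}
\maketitle

\section{Introduction}

For jointly distributed random variables $\xi_i$, $i\in N$, with finite ranges,
let $h(I)$ be the Shannon entropy of the variables indexed by $I\pdm N$. The
functions $h$ obtained in this way make up the \emph{entropy region} $\HNent$,
and the points of its closure $\clH$ are \emph{almost entropic}. The closure is
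a convex cone inside the cone $\HN$ of polymatroidal rank functions. For
$|N|\ge4$ it is smaller than $\HN$ \cite{ZhY} and is not polyhedral
\cite{M.inf}. When $N$ varies, membership in it is undecidable \cite{Yashfe}.
It is therefore natural to look for approximate descriptions. Mat\'u\v{s} and
Csirmaz \cite{MC} compared inner and outer approximations for four variables
and found a wide gap between them. This work asks how good an outer
approximation can be when $n=|N|$ grows.

The \emph{length} of a linear inequality is the number of its nonzero
coefficients. For $K\ge4$, let $\HNK$ be the cone cut out by all inequalities
of length at most $K$ that hold on $\HNent$. Then $\clH\pdm\HNK\pdm\HN$. Any
finite list of information inequalities, with arbitrary groups of variables
substituted for the variables, is accounted for by a single $K$. So is the
infinite family of all inequalities in at most $\log_2K$ variables.

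A standard use of such a cone is to bound $h(N)$ from above, given upper bounds
on some conditional entropies. The cone $\HN$ errs here by a factor of at most
$n$, for an elementary reason. The main result is that no $\HNK$ does
essentially better. For every $K$ and $\delta>0$ there are a constant $C$ and,
for all large $n$, a system of functional dependences on $n$ variables such
that, subject to these dependences and to $h(i)\le1$, $i\in N$,
\[
   \max_{h\in\HNK}\,h(N)\ge n^{1-\delta}\qquad\text{whereas}\qquad
   \max_{h\in\clH}\,h(N)\le C\,.
\]
See Theorem~\ref{T:main} and Corollary~\ref{C:ratio}. To our knowledge, this is
new even for the Shannon cone $\HN$.

Section~\ref{S:prel} collects the facts needed on selfadhesivity and generic
vectors. Section~\ref{S:local} introduces $K$-linear polymatroids, those which
cannot be told from linear ones by inspecting $K$ values. A $K$-linear matroid
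that is not selfadhesive is exhibited in Section~\ref{S:base}. In
Section~\ref{S:concat} it is concatenated with itself. The result is a block
which, in any selfadhesive polymatroid with the same dependences, is almost
spanned by a few random elements, too few to span it in the matroid. In
Section~\ref{S:main}, many blocks are linked through such small sets. For
entropy, the links make all blocks nearly equal. In the matroid, they are
harmless until the rank is almost linear in $n$. Applications are in
Section~\ref{S:appl}.

Gaps by a constant factor between $\HN$ and $\clH$ follow from Zhang-Yeung
inequality, see \cite{DFZ} for networks and \cite{ANS} for databases. Blasiak,
Kleinberg and Lubetzky \cite{BKL} showed how products turn constant gaps into
small powers of $n$. Dvir, Gopi, Gu and Wigderson \cite{DGGW} used a product of
this kind for systems of dependences, and the concatenation of
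Section~\ref{S:concat} is modeled on theirs. Limitations of inequalities in few
variables were found in secret sharing by Beimel and Orlov \cite{BO} and by
Mart\'{\i}n, Padr\'o and Yang \cite{MPY}. The example of Section~\ref{S:base}
combines a subspace arrangement going back to Kinser \cite{Kinser,MNW} with the
observation of \cite{MMRV} that three pairwise conditionally independent
variables behave as if they had a common part. The rank function in
Section~\ref{S:main} is in the spirit of Hrushovski's predimension \cite{Hr}
and of the matroids that Balcan and Harvey \cite{BH} built from expanders. What
is added here is the linking of blocks, which yields the optimal exponent, and
the proof that $K$-linearity survives every step.

Upper bounds on conditional entropies describe the worst-case size of a join
query \cite{GLVV,GT,ANS} and constrain the rates of index codes \cite{BKL}. For
a recent survey of the methods that produce information inequalities the reader
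is referred to \cite{Csirmaz}.

\section{Preliminaries}\label{S:prel}

This section fixes notation and recalls known facts. All ground sets are
finite. An element is identified with the corresponding singleton, and unions
are often written as juxtapositions. Matroid terminology follows \cite{Oxley}.

\subsection{}
A \emph{polymatroid} on $N$ is a nondecreasing submodular function $h$ on the
subsets of $N$ with $h(\pmn)=0$. It is a \emph{matroid} if it is integer and
$h(i)\le1$, $i\in N$. The expressions
\[
   h(I|W)=h(IW)-h(W)\quad\text{and}\quad h(I;J|W)=h(I|W)-h(I|JW)
\]
are nonnegative, the second one is symmetric in $I$ and $J$, and
\begin{equation}\label{E:triangle}
   h(I|W)\le h(I|J)+h(J|W)\,.
\end{equation}

A \emph{dependence} of a polymatroid $f$ is a pair $(I,i)$ with $f(i|I)=0$. Its
\emph{order} is $|I|$. A polymatroid $h$ \emph{obeys} $f$ if every dependence
of $f$ is a dependence of $h$. In this case, $I\pdm J$ and $f(I)=f(J)$ imply
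$h(I)=h(J)$. If only the dependences of order at most $C$ are required to hold
in $h$, then $h$ obeys $f$ \emph{up to order $C$}. Every dependence of $h$ is
also one of the contraction $h(\,\cdot\,|W)$.

\subsection{}
Let $O\pdm N$, and let $\pi$ be a bijection of $N$ onto a set $\pi(N)$ that
fixes $O$ pointwise and has $N\cap\pi(N)=O$. An \emph{adhesive extension} of
$h$ at $O$ is a polymatroid $\hat h$ on $N\cup\pi(N)$ such that
\[
   \hat h(I)=\hat h(\pi(I))=h(I)\,,\quad I\pdm N\,,\qquad\text{and}\qquad
   \hat h(N;\pi(N)|O)=0\,.
\]
The polymatroid $h$ is \emph{selfadhesive} if it has such an extension at every
$O\pdm N$. The selfadhesive polymatroids form a polyhedral cone that contains
$\HNent$, and thus $\clH$, see \cite{M.adh} and \cite[Section~5]{MC}.

\begin{lemma}\label{L:sa}
If $h$ is selfadhesive on $N$ and $W$ and $X_a$, $a\in A$, are subsets of $N$,
then $T\mapsto h(X_T|W)$ is selfadhesive on $A$. Here,
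$X_T=\bigcup_{a\in T}X_a$.
\end{lemma}

\begin{proof}
Given $O\pdm A$, let $\hat h$ be an adhesive extension of $h$ at $W\cup X_O$.
Assign $X_a$ to $a\in A$ and $\pi(X_a)$ to the copy of $a$, which is consistent
for $a\in O$. Evaluating $\hat h(\,\cdot\,|W)$ on unions of the assigned sets
gives a polymatroid that extends the function in question and its copy. The
extension is adhesive because
\[
   \hat h(X_A;\pi(X_A)|W X_O)\le\hat h(N;\pi(N)|W X_O)=0\,.\qedhere
\]
\end{proof}

In particular, restrictions, contractions and groupings of elements preserve
selfadhesivity.

\subsection{}
In this paper, a polymatroid $g$ is \emph{linear} if there are subspaces $E_i$,
$i\in N$, of a finite-dimensional space over $\Q$ with $g(I)=\dim E_I$, where
$E_I=\sum_{i\in I}E_i$. Reduction modulo a large prime shows that a positive
multiple of $g$ is entropic.

A choice of vectors or linear maps is \emph{generic} if it belongs to a
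suitable nonempty Zariski open set. Finitely many such requirements can always
be met at once. Rado's theorem \cite{Rado}, see also \cite{Lovasz}, states that
for subspaces $U$ and $F_e$, $e\in S$, and generic vectors $z_e\in F_e$
\begin{equation}\label{E:Rado}
   \dim\big(U+\langle z_e\colon e\in S\rangle\big)
     =\min_{T\pdm S}\,\big[\dim(U+F_T)+|S\sm T|\big]\,.
\end{equation}

\section{Locally linear polymatroids}\label{S:local}

From now on an integer $K\ge4$ is fixed. A function $f$ on the subsets of $N$
is \emph{$K$-linear} if for any $I_1,\ldots,I_K\pdm N$ there is a linear
polymatroid $g$ on $N$ such that
\[
   g\ge f\ \text{ on all subsets}\qquad\text{and}\qquad
   g(I_\kappa)=f(I_\kappa)\,,\quad 1\le\kappa\le K\,.
\]
Such a $g$ is called a \emph{witness} for these sets.

A $K$-linear function is integer and satisfies every information inequality of
length at most $K$. Thus it belongs to $\HNK$, and in particular it is a
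polymatroid. Direct sums and positive integer multiples of $K$-linear functions
are $K$-linear. The requirement $g\ge f$ makes the notion stable under
constructions defined by a minimum, such as the following relative of
convolution.

\begin{lemma}\label{L:subst}
Let $f$ be $K$-linear on $A$, and let $f_a$, $a\in A$, be $K$-linear on
pairwise disjoint sets $N_a$. Then
\begin{equation}\label{E:subst}
   F(I)=\min_{T\pdm A}\,\Big[f(T)+\sum_{a\in A\sm T}f_a(I\cap N_a)\Big]\,,
   \qquad I\pdm\bigcup_{a\in A}N_a\,,
\end{equation}
is $K$-linear. If $f$ and all $f_a$ are linear then so is $F$.
\end{lemma}

\begin{proof}
Assume first that $f$ is represented by subspaces $V_a$, and $f_a$ by subspaces
$E_i$, $i\in N_a$, of a space $W_a$. Choose generic linear maps
$\phi_a\colon W_a\to V_a$ and assign $\phi_a(E_i)$ to $i\in N_a$. For a given
$I$, a basis of $E_{I\cap N_a}$ is mapped to $f_a(I\cap N_a)$ generic vectors
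of $V_a$. Apply \eqref{E:Rado} with $U=0$ and with $V_a$ repeated that many
times. The minimum is attained by a set that contains, for each $a$, either all
repetitions of $V_a$ or none. Hence the span has dimension $F(I)$, and $F$ is
linear.

In general, given $I_1,\ldots,I_K$, let $T_\kappa$ attain the minimum for
$I_\kappa$. Take a witness $g$ of $f$ for the sets $T_\kappa$, and witnesses
$g_a$ of $f_a$ for the sets $I_\kappa\cap N_a$. Let $G$ be defined from $g$ and
$g_a$ as in \eqref{E:subst}. Then $G$ is linear and $G\ge F$. The choice
$T=T_\kappa$ shows that $G(I_\kappa)\le F(I_\kappa)$.
\end{proof}

When $A$ is a singleton, the lemma says that the truncation $\min\{s,g\}$ of a
linear polymatroid $g$ to an integer $s\ge0$ is linear.

\section{A locally linear matroid that is not selfadhesive}\label{S:base}

Let $m=K+2$ and $A=\{a,b,b',c_1,\ldots,c_m\}$. The indices $1,\ldots,m$ are
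read cyclically, and $D_i$ stands for the pair $c_{i-1}c_i$. Define $\varphi$
on the subsets of $A$ by $\varphi(\pmn)=0$,
\begin{gather*}
   \varphi(a)=2\,,\quad\varphi(b)=\varphi(b')=3\,,\quad
   \varphi(ab)=\varphi(ab')=4\,,\quad\varphi(bb')=5\,,\quad\varphi(abb')=6\,,\\
   \varphi(c_i)=m-2\quad\text{and}\quad\varphi(D_i)=m-1\quad\text{for }1\le i\le m\,,\\
   \varphi(bc_m)=\varphi(bc_1)=\varphi(bD_1)=m-1\,,\\
   \varphi(ac_i)=m-1\quad\text{for }1\le i<m\,,
\end{gather*}
and $\varphi(X)=m$ for all remaining sets $X$. In particular,
$\varphi(ac_m)=m$.

\begin{theorem}\label{T:base}
The function $\varphi$ is $K$-linear and is not selfadhesive.
\end{theorem}

\begin{proof}
Fix $1\le j<m$. In $\Q^m$, let $u$ be the sum of the first $j$ unit vectors and
$z$ the sum of the other ones. Let $H_i$ be the hyperplane $x_i=0$, so that
$z\in H_1$ and $u\notin H_1$. Put
\[
   E_a=\langle u,z\rangle\,,\quad E_b=\langle z,y_1,y_2\rangle\,,\quad
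   E_{b'}=\langle z,y_3,y_4\rangle\,,\quad E_{c_i}=H_i\cap H_{i+1}\,,
\]
where $y_1,y_2$ are generic in $H_1$ and $y_3,y_4$ in $\Q^m$. Let $g_j$ be the
corresponding linear polymatroid.

Since $m\ge6$, the vectors $u,z,y_1,\ldots,y_4$ are independent, and $g_j$
agrees with $\varphi$ on the subsets of $abb'$. The pair $D_i$ spans $H_i$, and
two elements $c_i$ that are not consecutive span $\Q^m$. By genericity, $b'c_i$
spans $\Q^m$ for all $i$. The set $bc_i$ spans $H_1$ if $i\in\{1,m\}$ and
$\Q^m$ otherwise. Since $E_a$ contains the all-one vector, it lies in no $H_i$.
Thus $aD_i$ and $abc_i$ span $\Q^m$. Finally, the projection of $E_a$ to the
coordinates $i$ and $i+1$ has dimension two if $i\in\{j,m\}$ and one otherwise.
It follows that $g_j$ equals $\varphi$ everywhere, except that
$g_j(ac_j)=\varphi(ac_j)+1$. There are $K+1$ values of $j$, so any $K$ sets
miss some $ac_j$, and then $g_j$ is a witness.

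Assume that $\varphi$ has an adhesive extension $\hat\varphi$ at $ab$, and let
$e=\pi(b')$. The function $\psi(X)=\hat\varphi(e;A|X)$, $X\pdm A$, is
nonnegative and nonincreasing, and $\psi(ab)=0$ by adhesivity. By the chain
rule,
\[
   \psi(a)=\varphi(b';b|a)=0\,,\quad\psi(b)=\varphi(b';a|b)=0\,,\quad
   \psi(\pmn)=\varphi(b';ab|\pmn)=1\,.
\]
For $X,Y,W\pdm A$
\[
   \psi(W)-\psi(XW)=\hat\varphi(e;X|W)\le\varphi(X;Y|W)+\hat\varphi(e;X|YW)\,,
\]
and the last term is at most $\psi(YW)$. Therefore,
\begin{equation}\label{E:psi}
   \psi(W)\le\psi(X)+\psi(Y)+\varphi(X;Y|W)\,.
\end{equation}

Since $\varphi(b|D_1)=0$, inequality \eqref{E:psi} with $X=Y=b$ gives
$\psi(D_1)=0$. For $1\le i<m$
\[
   \varphi(a;D_i|c_i)=(m-1)+(m-1)-(m-2)-m=0\,.
\]
Hence $\psi(D_i)=0$ implies $\psi(c_i)=0$ by \eqref{E:psi}, and then
$\psi(D_{i+1})=0$ by monotonicity. By induction, $\psi(D_m)=0$. Next,
$\varphi(D_m;D_1|c_m)=0$, so $\psi(c_m)=0$. But $\varphi(a;c_m|\pmn)=0$, and
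\eqref{E:psi} yields $\psi(\pmn)=0$, a contradiction.
\end{proof}

\begin{corollary}\label{C:base}
There is a connected $K$-linear matroid $\rho$ of rank $m$ that is not
selfadhesive.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{L:subst} to $\varphi$ and to free matroids on sets $N_x$,
$x\in A$, with $m$ elements each. The result is a $K$-linear matroid $\rho$
that takes the value $\varphi(X)$ on $\bigcup_{x\in X}N_x$. By
Lemma~\ref{L:sa}, it is not selfadhesive. The restriction to $N_x$ is uniform
of rank $\varphi(x)$, where $0<\varphi(x)<m$, so $N_x$ lies in one component.
If $N_x$ and $N_y$ lie in different components then
$\varphi(xy)=\varphi(x)+\varphi(y)$. This equality fails for the pairs $D_i$,
$ac_1$, $ab$ and $ab'$, which connect $A$.
\end{proof}

\section{Concatenation and small spanning sets}\label{S:concat}

Let $B$ be the ground set of the matroid $\rho$ from Corollary~\ref{C:base}.
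Let $\nu$ be the number of pairs $(J,i)$ where $J$ is a basis of $\rho$ and
$i\in J$. A \emph{random element} of $B$ is the second member of a uniformly
chosen pair. Since $\rho$ has no loops, each element has a positive
probability. A random element of $B^k$ has $k$ independent random elements of
$B$ as its coordinates.

\begin{lemma}\label{L:lambda}
There is $1\le\lambda<m$ such that every selfadhesive $h$ obeying $\rho$
satisfies $h(B)\le\lambda\,\E h(x)$, where $x$ is a random element of $B$.
\end{lemma}

\begin{proof}
The selfadhesive polymatroids that obey $\rho$ and have $\E h(x)=1$ form a
compact set. It contains the function equal to one on all nonempty sets. Let
$\lambda\ge1$ be the maximum of $h(B)$ over this set, attained at $h$. For each
basis $J$
\[
   \lambda=h(B)=h(J)\le\sum_{i\in J}h(i)\,,
\]
and averaging over $J$ gives $\lambda\le m$.

Assume $\lambda=m$. Then the above sum equals $m$ for every basis. Any two
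elements $i\ne j$ of a connected matroid lie in a common circuit, so there are
two bases that differ by exchanging $i$ for $j$. Hence $h(i)=h(j)$, and
$h$ equals one on all singletons. As $h(J)=|J|$ for bases, subadditivity forces
$h(I)=|I|$ for all independent sets $I$. Since $h$ obeys $\rho$, it follows
that $h=\rho$. This contradicts the choice of $\rho$.
\end{proof}

Define $\rho_k$ on $B^k$ by $\rho_1=\rho$ and
\begin{equation}\label{E:concat}
   \rho_{k+1}(I)=\min_{T\pdm B}\,\Big[m^k\rho(T)+\sum_{a\in B\sm T}\rho_k(I_a)\Big]\,,
   \qquad I\pdm B\times B^k\,,
\end{equation}
where $I_a=\{y\colon(a,y)\in I\}$. The set $a\times B^k$ is called the
\emph{row} of $a$.

\begin{lemma}\label{L:concat}
The function $\rho_k$ is a $K$-linear matroid of rank $m^k$. Every selfadhesive
$h$ obeying $\rho_k$ satisfies $h(B^k)\le\lambda^k\,\E h(x)$, where $x$ is a
random element of $B^k$.
\end{lemma}

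\begin{proof}
Induction on $k$ is used. By Lemma~\ref{L:subst}, $\rho_{k+1}$ is $K$-linear.
The choice $T=\pmn$ shows that it is at most one on singletons. For $X\pdm B$
\[
   \rho_{k+1}(X\times B^k)=m^k\min_{T\pdm B}\big[\rho(T)+|X\sm T|\big]=m^k\rho(X)\,.
\]
In particular, the rank is $m^{k+1}$.

Let $h$ be selfadhesive and obey $\rho_{k+1}$. By the last display,
$X\mapsto h(X\times B^k)$ obeys $\rho$. By \eqref{E:concat}, each dependence of
$\rho_k$, placed in a row, is a dependence of $\rho_{k+1}$. So the restriction
of $h$ to each row obeys $\rho_k$. All these polymatroids are selfadhesive by
Lemma~\ref{L:sa}. Lemma~\ref{L:lambda} and the induction hypothesis give
\[
   h(B^{k+1})\le\lambda\,\E h(a\times B^k)\le\lambda^{k+1}\,\E h\big((a,y)\big)
\]
for independent random elements $a\in B$ and $y\in B^k$.
\end{proof}

The following parameters, which depend on $k$, are kept in the sequel:
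\begin{equation}\label{E:param}
   \ell=|B|^k\,,\qquad t=\big\lfloor\tfrac12(m^k-1)\big\rfloor\,,\qquad
   \vare=\exp(-t/\lambda^k)\,,\qquad\omega=\nu^{kt}\,.
\end{equation}
Since $\lambda<m$, the number $\vare$ tends to zero as $k$ grows.

\begin{lemma}\label{L:sample}
There is a list $O_1,\ldots,O_\omega$ of independent sets of $\rho_k$, each
with at most $t$ elements, such that every selfadhesive $h$ obeying $\rho_k$
satisfies
\[
   \frac1\omega\sum_{j=1}^{\omega}h(B^k|O_j)\le\vare\,h(B^k)\,.
\]
\end{lemma}

\begin{proof}
For any $W\pdm B^k$, Lemma~\ref{L:concat} applies to the contraction
$h(\,\cdot\,|W)$. Thus, for a random element $x$,
\[
   \E h(B^k|Wx)=h(B^k|W)-\E h(x|W)\le(1-\lambda^{-k})\,h(B^k|W)\,.
\]
If $W$ consists of $t$ independent random elements, it follows by iteration
that $\E h(B^k|W)\le\vare\,h(B^k)$. Such a $W$ is generated by a uniform choice
among $\omega$ outcomes. For the $j$th outcome, let $O_j$ be a maximal
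independent subset of $W$ in $\rho_k$. Then $h(B^k|O_j)=h(B^k|W)$ because $h$
obeys $\rho_k$.
\end{proof}

\section{Linked blocks}\label{S:main}

This section proves the main result.

\begin{theorem}\label{T:main}
For every $K\ge4$ and $0<\delta<1$ there is a constant $C$ with the following
property. On every sufficiently large set $N$, $|N|=n$, there is a $K$-linear
matroid $f$ of rank at least $n^{1-\delta}$ such that
\begin{equation}\label{E:collapse}
   h(N)\le C\,\max_{i\in N}\,h(i)
\end{equation}
for each selfadhesive polymatroid $h$ that obeys $f$ up to order $C$. In
particular, \eqref{E:collapse} holds for each almost entropic $h$ that
obeys~$f$.

The same is true with $C\le(\log\log n)^{c}$ and rank at least
$n\exp(-(\log\log n)^{c})$, where $c$ depends only on $K$.
\end{theorem}

The proof is given after three lemmas. The first one provides the pattern of
links. Let $[L]=\{1,\ldots,L\}$ and $v\colon[L]\times[\Delta]\to[L]$. For
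$V\pdm[L]$ and $u\in[L]$ let $d_u$ be the number of $j$ with $v(u,j)\in V$, and
\[
   \ex(V)=\sum_{u\in V}d_u+\sum_{u\notin V}\max\{d_u-1,0\}\,.
\]
Let $P$ be the stochastic $L\times L$ matrix whose entry $P(u,w)$ is the
fraction of $j\in[\Delta]$ with $v(u,j)=w$.

\begin{lemma}\label{L:graph}
If $L$ is sufficiently large and $\Delta\ge16\ln^2L$ then $v$ can be chosen so
that
\begin{itemize}
\item[(i)] $\ex(V)\le2|V|$ whenever $|V|\le L/(100\Delta^4)$,
\item[(ii)] $\sum_w|P^d(u,w)-1/L|\le\frac18$ for all $u$, whenever
$\Delta^d\ge L^4$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose the values of $v$ independently and uniformly. Fix a nonempty $V$ as in
(i), and put $\sigma=|V|$, $p=\sigma/L$ and $\theta=1/(\Delta^2p)\ge1$. The
numbers $d_u$ are independent, and $d_u=j$ has probability at most
$(\Delta p)^j/j!$. Since $\Delta p\,\theta\le1$ and $(\Delta p)^2\theta=p$,
\[
   \E\theta^{d_u}\le e\qquad\text{and}\qquad
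   \E\theta^{\max\{d_u-1,0\}}\le1+p\sum_{j\ge2}\frac1{j!}\le e^{p}\,.
\]
Hence $\E\theta^{\ex(V)}\le e^{2\sigma}$, and $\ex(V)\ge2\sigma$ has
probability at most $(e\Delta^2p)^{2\sigma}$. There are at most $(e/p)^\sigma$
sets of size $\sigma$. Thus (i) fails with probability at most
$\sum_{\sigma\ge1}(e^3/100)^\sigma<\frac13$.

Let $\mathbf 1$ be the all-one column, $e_u$ the unit columns and
$J=\mathbf 1\mathbf 1^{T}/L$. Then $P-J$ is the sum of the independent centered
matrices $Z_{u,j}=\Delta^{-1}e_u(e_{v(u,j)}-\mathbf 1/L)^T$. Each of them has
spectral norm at most $1/\Delta$, and so have the sums
\[
   \sum\E Z_{u,j}Z_{u,j}^T=\frac{1-1/L}{\Delta}\,\mathrm{Id}\qquad\text{and}\qquad
   \sum\E Z_{u,j}^TZ_{u,j}=\frac1\Delta(\mathrm{Id}-J)\,.
\]
When the summands have norm at most $R$ and these two sums have norm at most
$S$, the matrix Bernstein inequality \cite[Theorem~1.6]{Tropp} bounds the
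probability of $\|P-J\|\ge\eta$ by $2L\exp(-\eta^2/(2S+2R\eta/3))$. For
$\eta=\Delta^{-1/4}$ this is at most
$2L\exp(-\frac38\sqrt\Delta)\le2L^{-1/2}$. Hence some $v$ satisfies (i) and
$\|P-J\|\le\eta$.

Let $q_j$ be row $u$ of $P^j$, and $\xi_j$ its Euclidean distance from the
uniform distribution. Since $q_jJ$ is uniform,
\[
   \xi_{j+1}=\|q_j(P-J)\|\le\eta\,(\xi_j+L^{-1/2})\,,\qquad\xi_0\le1\,.
\]
So the sum in (ii) is at most
$\sqrt L\,\xi_d\le\sqrt L\,\eta^d+\eta/(1-\eta)$. Here $\eta^d\le1/L$, and
$\eta$ tends to zero as $L$ grows.
\end{proof}

Fix $k$, the parameters \eqref{E:param}, and $L$, $\Delta$ and $v$ as in
Lemma~\ref{L:graph}, with $\Delta$ a multiple of $\omega$. Repeat the list from
Lemma~\ref{L:sample} periodically to get $O_1,\ldots,O_\Delta$. Put
\[
   s=\big\lfloor L/(100K\Delta^4)\big\rfloor
\]
and assume that $s\ge1$. The ground set $M=[L]\times B^k$ is the union of the
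\emph{blocks} $B_u=u\times B^k$. Let $\bar\rho$ be the direct sum of copies of
$\rho_k$ on the blocks. It is a $K$-linear matroid of rank $m^kL$.

A \emph{link} is a triple $e=(u,j,x)$ with $u\in[L]$, $j\in[\Delta]$ and
$x\in O_j$. Its \emph{source} is $v(u,j)$ and its \emph{target} is the element
$(u,x)$. Let $X_e$ consist of the block $B_{v(u,j)}$ and the target. For a set
$T$ of links, $X_T$ is the union of $X_e$ over $e\in T$, and $V(T)$ is the set
of sources. Call $T$ \emph{admissible} if $|V(T)|\le Ks$. The matroid is
defined by
\begin{equation}\label{E:f}
   f(I)=\min\Big\{\,s\,,\ \min_{T\text{ admissible}}
      \big[\bar\rho(I\cup X_T)-|T|\big]\Big\}\,,\qquad I\pdm M\,.
\end{equation}

\begin{lemma}\label{L:f}
The function $f$ is a $K$-linear matroid of rank $s$. It obeys $\bar\rho$, and
$f(X_e)=f(B_w)$ for each link $e$ with the source $w$.
\end{lemma}

\begin{proof}
The key estimate is
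\begin{equation}\label{E:key}
   \bar\rho(X_T)-|T|\ge|V(T)|\qquad\text{for admissible }T\,.
\end{equation}
To prove it, let $V=V(T)$, let $d_u$ refer to this set, and let $\tau_u$ be the
number of links of $T$ with the target in $B_u$. Then $\tau_u\le td_u$. If
$u\in V$ then $X_T$ contains $B_u$, so
\[
   \bar\rho(X_T\cap B_u)-\tau_u\ge m^k-td_u\,.
\]
If $u\notin V$ and $d_u\ge1$, pick $j$ with $v(u,j)\in V$. The links
$(u,j,x)\in T$ have distinct targets, which form an independent set. At most
$t(d_u-1)$ other links are counted by $\tau_u$. Hence
\[
   \bar\rho(X_T\cap B_u)-\tau_u\ge-t(d_u-1)\,.
\]
If $d_u=0$ then $\tau_u=0$. Summing over $u$ and using Lemma~\ref{L:graph}(i),
the left-hand side of \eqref{E:key} is at least
$m^k|V|-t\,\ex(V)\ge(m^k-2t)|V|\ge|V|$.

It follows from \eqref{E:key} that if $f(I)<s$ then any $T$ attaining the inner
minimum in \eqref{E:f} has $|V(T)|<s$.

Let $I_1,\ldots,I_K\pdm M$. If $f(I_\kappa)<s$, let $T_\kappa$ attain the inner
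minimum, and otherwise let $T_\kappa=\pmn$. The union $S$ of the $K$ sets
$T_\kappa$ is admissible, and so are its subsets. Let $g_0$ be a witness of
$\bar\rho$ for the sets $I_\kappa\cup X_{T_\kappa}$, represented by subspaces
$E_i$. For $e\in S$ choose a generic vector $z_e\in E_{X_e}$, and let $Z$ be
the span of these vectors. By \eqref{E:Rado},
\[
   \dim(E_I+Z)=|S|+\min_{T\pdm S}\,\big[g_0(I\cup X_T)-|T|\big]\,,
   \qquad I\pdm M\,.
\]
For $I=\pmn$ the minimum is zero, due to $g_0\ge\bar\rho$ and \eqref{E:key}.
Thus $\dim Z=|S|$, and the images of the subspaces $E_i$ modulo $Z$ represent
\[
   g_1(I)=\min_{T\pdm S}\,\big[g_0(I\cup X_T)-|T|\big]\,.
\]
The truncation $g=\min\{s,g_1\}$ is linear, and $g\ge f$. If $f(I_\kappa)<s$,
the choice $T=T_\kappa$ gives $g(I_\kappa)\le f(I_\kappa)$. If
$f(I_\kappa)=s$, the same inequality is trivial. Hence $g$ is a witness, and
$f$ is $K$-linear. It is a matroid because $f\le\bar\rho$.

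An admissible $T$ satisfies
\[
   |T|\le t\sum_ud_u\le t\big(L+\ex(V(T))\big)\le t(L+2Ks)\le2tL\le(m^k-1)L\,.
\]
Therefore $\bar\rho(M)-|T|\ge L\ge s$, and $f(M)=s$.

If $\bar\rho(i|I)=0$ then adding $i$ to $I$ changes no bracket in \eqref{E:f}.
So $f$ obeys $\bar\rho$. Finally, let $e$ be a link with the source $w$. It is
enough to show $f(X_e)\le f(B_w)$ when $f(B_w)<s$. Let $T$ attain the inner
minimum for $B_w$. If $e\in T$ then $X_e\cup X_T=B_w\cup X_T$, and the
inequality follows. Otherwise $T\cup e$ is admissible, and
\[
   f(X_e)\le\bar\rho(X_e\cup X_T)-|T|-1\le\bar\rho(B_w\cup X_T)-|T|=f(B_w)\,,
\]
as $X_e$ has at most one element outside $B_w$.
\end{proof}

\begin{lemma}\label{L:collapse}
Assume that $\Delta^d\ge L^4$ and $d\vare\le\frac18$ for an integer $d$. Then
every selfadhesive $h$ that obeys $f$ up to order $\ell$ satisfies
$h(M)\le2\max_u h(B_u)$.
\end{lemma}

\begin{proof}
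Put $\alpha=\max_uh(B_u)$. Each block has $\ell$ elements. By Lemma~\ref{L:f},
the restriction of $h$ to each block obeys $\rho_k$, and
$h(u\times O_j|B_{v(u,j)})=0$ for all $u$ and $j$. By \eqref{E:triangle},
\[
   h(B_u|B_{v(u,j)})\le h(B_u|u\times O_j)\,.
\]
Averaging over $j$ and applying Lemma~\ref{L:sample} to the block $B_u$,
\[
   \sum_wP(u,w)\,h(B_u|B_w)\le\vare\alpha\,,\qquad u\in[L]\,.
\]
Inequality \eqref{E:triangle}, used along a walk of $d$ steps governed by $P$,
gives
\[
   \sum_wP^d(u,w)\,h(B_u|B_w)\le d\vare\alpha\le\alpha/8\,.
\]
As $0\le h(B_u|B_w)\le\alpha$, Lemma~\ref{L:graph}(ii) implies
\begin{equation}\label{E:avg}
   \frac1L\sum_wh(B_u|B_w)\le\alpha/4\,,\qquad u\in[L]\,.
\end{equation}
Averaging \eqref{E:avg} over $u$ provides an index $z$ with
$\frac1L\sum_wh(B_w|B_z)\le\alpha/4$. Then, for \emph{every} $u$,
\[
   h(B_u|B_z)\le\frac1L\sum_w\big[h(B_u|B_w)+h(B_w|B_z)\big]\le\alpha/2\,.
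\]

The contraction $h'=h(\,\cdot\,|B_z)$ is selfadhesive and has all dependences
of $h$. It is at most $\alpha/2$ on each block, and $h(M)\le\alpha+h'(M)$. The
argument can thus be repeated with $h'$. After $j$ rounds,
\[
   h(M)\le\alpha\,(1+2^{-1}+\cdots+2^{1-j})+2^{-j}\alpha L\,,
\]
where the last term bounds the rank of the remaining contraction by
subadditivity. It remains to let $j$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Put $d=\lceil20/\delta\rceil$ and fix $k$ so large that $d\vare\le\frac18$.
Then $\ell$ and $\omega$ do not depend on $n$. Let $L=\lfloor n/\ell\rfloor$,
and let $\Delta$ be the least multiple of $\omega$ that is at least
$n^{\delta/5}$. For large $n$, the assumptions of Lemmas~\ref{L:graph}
and~\ref{L:collapse} hold and $\Delta\le2n^{\delta/5}$. Hence
$s\ge n^{1-\delta}$.

Extend the matroid \eqref{E:f} from $M$ to a set $N$ with $n$ elements by
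adding loops. It remains $K$-linear of rank $s$. Put $C=2\ell$. A selfadhesive
$h$ that obeys the matroid up to order $C$ vanishes on the loops. By
Lemma~\ref{L:collapse},
\[
   h(N)=h(M)\le2\max_uh(B_u)\le C\max_{i\in N}h(i)\,.
\]

For the second assertion, put $d=\lceil4\log_2n\rceil$ and let $k$ be least
with $d\vare\le\frac18$. Since $t\ge m^k/4$, this inequality holds once
$(m/\lambda)^k\ge4\ln(8d)$. Thus $k=O(\log\log\log n)$, and $\ell$, $t$ and
$\ln\omega$ are bounded by a power of $\log\log n$. Let
$L=\lfloor n/\ell\rfloor$ again, and let $\Delta$ be the least multiple of
$\omega$ that is at least $16\ln^2n$. Then $\Delta^d\ge2^d\ge L^4$, and both
$C=2\ell$ and $s$ satisfy the stated bounds for a suitable $c$.
\end{proof}

\begin{remark}
Nothing but selfadhesivity was used about entropy. On the systems of
dependences constructed here, the polyhedral cone of selfadhesive polymatroids
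thus improves on $\HNK$ by almost the largest possible factor. This gives a
quantitative form to the view, expressed in \cite[Section~5]{MC}, that
selfadhesivity is a strong tool.
\end{remark}

\section{Consequences}\label{S:appl}

Consider a finite system of constraints of the form $h(I|J)\le c_{I,J}$ with
$c_{I,J}\ge0$. Assume that the maximum of $h(N)$ over $\HNK$ subject to the
system is finite and positive, and divide it by the corresponding maximum over
$\clH$. Let $\gamma_K(n)$ be the supremum of these ratios over all such systems
on $n$ elements.

\begin{corollary}\label{C:ratio}
For every $K\ge4$ there is $c$ such that, for large $n$,
\[
   n\exp\big(-(\log\log n)^{c}\big)\le\gamma_K(n)\le n\,.
\]
The same bounds hold with $\HN$ in the place of $\HNK$.
\end{corollary}

\begin{proof}
For the lower bound, take the matroid $f$ from the second part of
Theorem~\ref{T:main}. The system consists of its dependences and the
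constraints $h(i)\le1$, $i\in N$. It is satisfied by $f\in\HNK\pdm\HN$, while
the maximum over $\clH$ is at most $C$.

For the upper bound, let $f\in\HN$ satisfy a given system and
$\theta=f(N)/n>0$. Starting from $Z=\pmn$, add to $Z$ an element $i\notin Z$
with $f(i|Z)<\theta$ as long as there is one. The process stops at some
$Z\ne N$, since otherwise $f(N)<n\theta$. Let $g(I)=0$ for $I\pdm Z$ and
$g(I)=\theta$ otherwise. This function is entropic: give one variable of
entropy $\theta$ to all elements outside $Z$. If $g(I|J)>0$ then $J\pdm Z$ and
$I$ contains some $i\notin Z$, so that
\[
   f(I|J)\ge f(i|Z)\ge\theta=g(I|J)\,.
\]
Hence $g$ satisfies the system, and $g(N)=f(N)/n$.
\end{proof}

A \emph{join query} on attributes $N$ is specified by a family of subsets of
$N$. Given a relation on each of the subsets, its answer consists of the tuples
indexed by $N$ whose projections belong to all the relations. The relations may
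be required to satisfy functional dependences. Suppose that each relation has
at most $R$ tuples. The entropy function $h$ of the uniform distribution on a
nonempty answer has the required dependences and is at most $\ln R$ on each of
the subsets. Maximizing $h(N)$ under these constraints over $\HN$ gives the
polymatroid bound on the logarithm of the size of the answer \cite{GLVV,ANS}.
Maximizing over $\HNK$ gives its refinement by all inequalities of length at
most $K$.

\begin{corollary}\label{C:join}
For every $K\ge4$ and $0<\delta<1$ there are a constant $C$ and, for large $n$,
a join query with functional dependences that has $n$ attributes, relations of
arity at most $C+1$, and the following properties. If all relations have at
most $R$ tuples then the answer has at most $R^{C}$ tuples. The bound on the
size of the answer obtained from $\HNK$ is at least $R^{\,n^{1-\delta}}$.
\end{corollary}

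\begin{proof}
Take $f$ and $C$ from Theorem~\ref{T:main} with $\delta/2$ in the place of
$\delta$. Use a unary relation on each attribute. For each dependence $(I,i)$
of $f$ of order at most $C$, use a relation on $Ii$ in which $I$ is required to
determine $i$. The first assertion follows from \eqref{E:collapse}. The
function $(\ln R/C)f$ belongs to $\HNK$ and meets all constraints. Its value at
$N$ is at least $n^{1-\delta}\ln R$ for large $n$.
\end{proof}

In \emph{index coding}, $n$ independent uniform messages of equal length are
encoded into one broadcast $z$. Each receiver $(I,i)$ has to recover the
message $i$ from $z$ and the messages in $I$. The \emph{broadcast rate} is the
infimum of the length of $z$, measured in message lengths. Sending everything
gives the rate $n$. Lower bounds are obtained by minimizing $F(z)$ over a cone
of functions $F$ on the subsets of $Nz$, subject to $F(I)=|I|$ for $I\pdm N$,
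$F(z|N)=0$, and $F(i|Iz)=0$ for all receivers, cf.\ \cite{BKL}.

\begin{corollary}\label{C:index}
For every $K\ge4$ and $0<\delta<1$ there are a constant $C$ and, for large $n$,
an instance of index coding with $n$ messages whose broadcast rate is at least
$n-C$, whereas the information inequalities of length at most $K$ give no lower
bound above $n-n^{1-\delta}$.
\end{corollary}

\begin{proof}
Take $f$ and $C$ from Theorem~\ref{T:main} with $K+1$ in the place of $K$. The
receivers are the dependences of $f$ of order at most $C$. Let $H$ be the
entropy function of the messages and the broadcast of some code, in units of
the message length. Then $h=H(\,\cdot\,|z)$ is selfadhesive on $N$, obeys $f$
up to order $C$, and is at most one on singletons. Hence
$n-H(z)\le h(N)\le C$.

The function given by $F(I)=|I|$ and $F(Iz)=n-f(N)+f(I)$, $I\pdm N$, meets the
constraints and has $F(z)\le n-n^{1-\delta}$. Given $K$ subsets of $Nz$, let
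$g$ be a witness of $f$ for their intersections with $N$ and for $N$ itself.
Replace each subspace representing $g$ by a generic vector in it. By
\eqref{E:Rado}, and since $f$ is a matroid, the new rank function lies between
$f$ and $g$. So it is again a witness, now represented by vectors. In $\Q^N$,
assign the coordinate axes to the messages, and to $z$ the space of linear
relations among these vectors. This linear polymatroid agrees with $F$ on the
given $K$ sets. Thus $F$ satisfies all information inequalities of length at
most~$K$.
\end{proof}

The two bounds of Corollary~\ref{C:ratio} determine the exponent of
$\gamma_K(n)$ but not its exact order. Whether $\gamma_K(n)$ is linear in $n$
is left open.

\end{document}
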